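\documentclass[12pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bx}{\mathbf x}
\newcommand{\ff}{\mathbf f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fs}{\mathfrak s}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Breakdown of strong bores]{Finite-time breakdown of strong water-wave bores}
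\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unsteady irrotational gravity water waves, in two or three dimensions, that connect two uniform streams over a flat bed. We prove that the classical solution has a finite lifespan whenever the end states produce a bore whose depth ratio exceeds an absolute constant. The initial profile is arbitrary, and the free surface is allowed to overturn. Averaged equations for a hypothetical global solution are first derived by weighting the balance laws with the velocity potential, and are then shown to have no solution.
\end{abstract}

\maketitle

\section{Introduction}

We consider the time-dependent motion of a layer of water that approaches different uniform streams at the two ends of a horizontal channel. The flow is incompressible, inviscid, and irrotational, gravity is the only restoring force, and the surface pressure is constant. Our concern is with bores, in which one stream advances into the other and raises its level. We prove that a sufficiently strong bore cannot remain smooth for all time, whatever its initial shape.

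Rayleigh~\cite{Rayleigh} observed that a transition between uniform streams which conserves mass and momentum must lose energy. A smooth ideal flow dissipates nothing, so the surplus has to be stored in waves. In the experiments of Favre~\cite{Favre}, weak bores do develop a smooth wave train, but the leading wave breaks once the depth ratio exceeds about $1.28$. Benjamin and Lighthill~\cite{BL} related the wave train to the invariants of steady flow, and undular and breaking bores have since been studied through long-wave models and numerical computation~\cite{Peregrine,TP,EGS}. To our knowledge, it has not been proved for the Euler equations that all bores above some strength break. Such a proof must exclude every unsteady wave motion that might absorb the energy, over an unbounded time interval and far from any perturbative regime.

For steady flows, the obstruction is well understood. A unidirectional layer under constant pressure carries no monotone front; see Chen, Walsh, and Wheeler~\cite{CWW}. Recently, Chu, Wang, and Zhang~\cite{CWZ} showed that a step in the surface pressure can sustain such fronts, and continued them along two global branches. One of their limiting alternatives is that the ratio of the two depths becomes unbounded. The present work starts from the complementary question of what becomes of a large front when no pressure holds it in place.

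The Cauchy problem for water waves is locally well posed~\cite{Wu,Lannes}, also for data that do not decay~\cite{ABZ}. Castro, C\'ordoba, Fefferman, Gancedo, and L\'opez-Fern\'andez~\cite{Turning} constructed graphs that turn over. Splash singularities were constructed by Castro, C\'ordoba, Fefferman, Gancedo, and G\'omez-Serrano~\cite{Splash} and by Coutand and Shkoller~\cite{CS}. These solutions are obtained by starting at or near the final configuration. Arguments by contradiction, in the spirit of Sideris~\cite{Sideris}, apply to larger classes of data but have required other geometries. Zhou~\cite{Zhou} used the positivity of the pressure and a virial inequality in a tank where the ends of the surface are pinned, and Coutand~\cite{Coutand} used differential inequalities for moving interfaces in the plane. For recent work on collapsing cavities, see Luo and Yang~\cite{LY}.

Our tools have several sources. The conservation laws of water waves were classified by Benjamin and Olver~\cite{BO}. For surfaces that are graphs, Alazard, Ifrim, and Tataru~\cite{AIT} obtained a Morawetz inequality from the momentum law, and Alazard and Zuily~\cite{AZ} proved an exact virial theorem. The action inequality of Section~\ref{sec:average} is a localized, one-sided counterpart of the latter which needs no assumption on the geometry. We also use the relative energy method of Dafermos~\cite{Dafermos} and DiPerna~\cite{DiPerna}, and Serre's compensated integrability~\cite{Serre1,Serre2}.

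In the present problem, the depths $h_\pm$ and velocities $u_\pm$ at $x=\pm\infty$ are prescribed. Let $d$ be the smaller depth and $H$ the larger. The main result, Theorem~\ref{thm:main}, provides an absolute constant $K$ such that every classical solution has a finite lifespan if
\[
u_--u_++2\sqrt{gH}\ \ge\ K\sqrt{gd}.
\]
This condition holds whenever the shallow-water Riemann problem for the same end states contains a bore of depth ratio at least $1+\sqrt2K$. It covers strong hydraulic jumps, colliding streams, and the breaking of a dam onto shallow water. The threshold does not depend on the steepness or length of the initial transition, nor on the width of the channel. Since overturned surfaces are admitted, the conclusion is the end of the classical solution, and not only the appearance of a vertical tangent.

We suppose that a global solution exists and average it over large lengths and times. The limit satisfies the shallow-water balance laws with unknown wave stresses, and further information is needed to control these. It comes from the velocity potential. Along a particle path the potential increases by the action, while on the bed it is a subsolution of a Hamilton--Jacobi equation. The main analytical difficulty is to relate these two facts when the surface may be arbitrarily folded. Multiplying the energy law by a function of the potential gives a space-time $L^4$ bound for the velocity. With this bound, the vertical momentum law shows that, in the limit, almost every particle has the same potential as the bed below it. It follows that a bore needs a definite amount of potential energy, and for a strong bore this amount is not available.

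The paper is organized as follows. Section~\ref{sec:formulation} defines classical fronts and derives the weighted balance laws. Section~\ref{sec:estimates} proves uniform estimates for global fronts, and Section~\ref{sec:average} constructs the averaged flow. Section~\ref{sec:dam} treats fronts with very different end depths. Section~\ref{sec:collision} treats comparable depths and completes the proof. Finally, Section~\ref{sec:examples} gives examples, including the fronts of~\cite{CWZ}.

We close the introduction with some notation. We write $s_+=\max\{s,0\}$ and $a(s)=\min\{1,(2-s)_+\}$. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Integrable functions are identified with the measures they define, and inequalities between measures are written as if they were pointwise. The dependence of the constants $C$ is specified in each section, and $C_0$ is always absolute.

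\section{Classical fronts and balance laws}\label{sec:formulation}

\subsection{Governing equations}
Let $\bx=(x,z,y)$, where $x\in\R$ runs along the channel, $z\in\T=\R/\ell\mathbb Z$ runs across it, and $y\ge0$ is the height above the bed $\cB=\{y=0\}$. The period $\ell$ is arbitrary, and $dz$ is normalized so that $\T$ has measure one. Two-dimensional flows are those independent of $z$. The fluid has unit density and occupies a domain $\Omega_t$ bounded by $\cB$ and a free surface $\mathcal S_t$. The velocity $U=(u,w,v)=\nabla\phi$ and the pressure $p$ satisfy
\begin{equation}\label{eq:euler}
\begin{aligned}
&\Delta\phi=0,\qquad \phi_t+\tfrac12|U|^2+gy+p=0&&\text{in }\Omega_t,\\
&v=0\ \text{ on }\cB,\qquad p=0\ \text{ on }\mathcal S_t,
\end{aligned}
\end{equation}
where $g>0$. We denote by $\mathbf e_x,\mathbf e_y$ the unit vectors in the $x$ and $y$ directions.

\begin{definition}[Classical front]\label{def:front}
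Let $h_\pm>0$ and $u_\pm\in\R$. A \emph{classical front} on $[0,T_*)$ with end states $(h_\pm,u_\pm)$ is a solution of \eqref{eq:euler} with the following properties on every compact time interval.
\begin{enumerate}
\item[(i)] $\mathcal S_t$ is an embedded $C^1$ surface of bounded height, disjoint from $\cB$. The potential $\phi$ is $C^2$ in $(t,\bx)$ up to the boundary, and the flow of $U$ maps $\overline{\Omega_0}$ diffeomorphically onto $\overline{\Omega_t}$.
\item[(ii)] For large $|x|$, the surface is a graph $y=\eta(t,x,z)$. As $x\to\pm\infty$, uniformly in the other variables,
\[
\eta\to h_\pm,\qquad U\to u_\pm\mathbf e_x,\qquad p-g(h_\pm-y)\to0.
\]
\item[(iii)] At $t=0$, the functions $\eta-h_\pm$ and $U-u_\pm\mathbf e_x$ are square integrable near $x=\pm\infty$.
\end{enumerate}
The front is \emph{global} if $T_*=\infty$.
\end{definition}

No bound is assumed to be uniform as $t\to T_*$. Set
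\begin{equation}\label{eq:c}
d=\min\{h_-,h_+\},\qquad H=\max\{h_-,h_+\},\qquad c=u_--u_++2\sqrt{gH}.
\end{equation}
The class of classical fronts is invariant under the reflection $x\mapsto-x$, under Galilean transformations, and under changes of the units of length and time. The ratios $H/d$ and $c/\sqrt{gd}$ are unchanged by these operations. We write $(h_0,u_0)(x)=(h_\pm,u_\pm)$ for $\pm x>0$, and $\Phi_0(x)=u_0(x)x$. By (ii),
\begin{equation}\label{eq:phi0}
\phi(0,\bx)=\Phi_0(x)+o(|x|)\qquad\text{as }|x|\to\infty.
\end{equation}

\begin{lemma}[Sign of the pressure]\label{lem:sign}
We have $p\ge0$. For $\bx,\bx'\in\cB$ and $t'<t$,
\begin{equation}\label{eq:hopflax}
\phi(t,\bx)\le\phi(t',\bx')+\frac{|\bx-\bx'|^2}{2(t-t')}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\phi_t$ is harmonic, $\Delta p=-|\nabla U|^2\le0$. By (ii), a negative infimum of $p$ would be attained. This is impossible on $\mathcal S_t$, where $p=0$, and on $\cB$, where $p_y=-g$. The strong maximum principle excludes an interior point. Along a path in $\cB$ with constant velocity $k$, the derivative of $\phi$ equals $k\cdot U-\frac12|U|^2-p\le\frac12|k|^2$, which gives \eqref{eq:hopflax}.
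\end{proof}

\subsection{Multipliers depending on the potential}
Define the energy and Lagrangian densities by
\[
e=\tfrac12|U|^2+gy,\qquad \cL=\tfrac12|U|^2-gy.
\]
For a function $f(t,\bx,s)$ we write $Df=f_t+U\cdot\nabla f$. All derivatives of $f$ are taken at fixed $s$, and the result is then evaluated at $s=\phi(t,\bx)$.

\begin{lemma}[Weighted balance laws]\label{lem:balance}
Let $f(t,\bx,s)$ be a $C^1$ function and $\ff(t,\bx,s)$ a $C^1$ vector field which, evaluated at $s=\phi$, vanish together with their derivatives for large $|x|$. Then
\begin{align}
\frac d{dt}\int_{\Omega_t}f&=\int_{\Omega_t}Df+f_s(\cL-p),\label{eq:mass}\\
\frac d{dt}\int_{\Omega_t}\ff\cdot U&=\int_{\Omega_t}\bigl(D\ff\cdot U+p\dv\ff-g\,\ff\cdot\mathbf e_y+(\ff_s\cdot U)\cL\bigr)+\int_{\cB}p\,\ff\cdot\mathbf e_y,\label{eq:momentum}\\
\frac d{dt}\int_{\Omega_t}fe&=\int_{\Omega_t}f_te+(e+p)\bigl(U\cdot\nabla f+f_s\cL\bigr).\label{eq:energy}
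\end{align}
\end{lemma}
\begin{proof}
Along a particle path,
\begin{equation}\label{eq:paths}
\dot\phi=\cL-p,\qquad\dot U=-\nabla p-g\mathbf e_y,\qquad\dot e=-U\cdot\nabla p.
\end{equation}
The flow preserves volume, so \eqref{eq:mass} follows. For \eqref{eq:momentum}, we integrate $-\ff\cdot\nabla p$ by parts. This produces $p(\dv\ff+\ff_s\cdot U)$ and the integral over $\cB$, and the term $p\,\ff_s\cdot U$ cancels the one coming from $\dot\phi$. For \eqref{eq:energy}, integrating $-fU\cdot\nabla p$ by parts produces $p(U\cdot\nabla f+f_s|U|^2)$, and we use $|U|^2-e=\cL$.
\end{proof}

By mollification, the time-integrated identities also hold for Lipschitz multipliers that do not depend on $s$.

\subsection{Relative energy}
Let $\av f(t,x)$ denote the integral of $f$ in $(z,y)$ over the cross-section of $\Omega_t$ at $x$. A \emph{reference pair} on $[0,t_1]$ is a pair of Lipschitz functions $\bar h(t,x)\ge0$ and $\bar u(t,x)$ that equal $(h_\pm,u_\pm)$ for large $\pm x$ and are $C^1$ up to both sides of finitely many lines $x=x_j+k_jt$. We define
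\begin{equation}\label{eq:relative}
\begin{aligned}
\fe&=\av{\tfrac12|U-\bar u\mathbf e_x|^2+g(y-\bar h)}+\tfrac12g\bar h^2,& r_1&=\bar u_t+\bar u\bar u_x+g\bar h_x,\\
\fs&=\av{(u-\bar u)^2+p-g\bar h}+\tfrac12g\bar h^2,& r_2&=\bar h_t+(\bar h\bar u)_x,
\end{aligned}
\end{equation}
and $\cE(t)=\int\fe\,dx$. The potential part of $\fe$ is the integral of $g|y-\bar h|$ over the symmetric difference of the cross-section and $\{y<\bar h\}$. It is at least $\frac g2(\av1-\bar h)^2$, because $\av y\ge\frac12\av1^2$. In particular, $\fe\ge0$.

Lemma~\ref{lem:balance} gives the conservation laws for $\av1$, $\av u$, and $\av e$, with fluxes $\av u$, $\av{u^2+p}$, and $\av{u(e+p)}$. Combining them, we obtain
\begin{equation}\label{eq:relid}
\cE(t)=\cE(0)-\int_0^t\!\!\int\bigl(\bar u_x\,\fs+\av{u-\bar u}\,r_1+g(\av1-\bar h)\,r_2\bigr)\,dx\,dt'.
\end{equation}
Indeed, the flux of $\fe$ is
\[
\av{u(e+p)}-\bar u\av{u^2+p}+(\tfrac12\bar u^2-g\bar h)\av u+\tfrac12g\bar h^2\bar u,
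\]
which tends to zero at both ends by (ii). Since $\cE(0)<\infty$ by (iii), the relative energy is finite at all times.

\section{Uniform estimates for global fronts}\label{sec:estimates}

In this section and the next we fix a global classical front. The parameter $T$ is large, and
\[
R=T^{3/4}.
\]
Constants may depend on the front and on the test functions, but not on $T$. The symbol $\iint$ denotes integration over the region of space-time occupied by the fluid, subject to any restrictions displayed, and $\iint_\cB$ denotes integration in time and over the bed.

\subsection{Energy and velocity bounds}
Let $\cE_T$ be the relative energy for the time-independent reference pair that interpolates linearly between the end states on $[-T,T]$. For measurable $S\subset\Omega_t$ and $Y\ge2H$, we have
\begin{equation}\label{eq:sets}
\int_Se\le2\cE_T(t)+C|S|,\qquad|\Omega_t\cap\{y\ge Y\}|\le\frac{C\cE_T(t)}{Y}.
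\end{equation}

\begin{lemma}[Energy and pressure]\label{lem:apriori}
We have
\[
\sup_{t\le T}\cE_T(t)\le CT,\qquad\iint_{t,|x|\le T}(1+e+p)\le CT^2.
\]
\end{lemma}
\begin{proof}
Clearly $\cE_T(0)\le CT$. In \eqref{eq:relid}, the coefficients $\bar u_x,r_1,r_2$ are $O(1/T)$ and vanish for $|x|>T$. The factors multiplying them are bounded by $C(1+\fe)+\av p$. Hence, for $t\le T$,
\begin{equation}\label{eq:gronwall}
\cE_T(t)\le CT+\frac CT\int_0^t\cE_T+\frac CT\,\Pi(t),\qquad\Pi(t):=\int_0^t\!\!\int_{-T}^T\av p\,dx\,dt'.
\end{equation}
We apply \eqref{eq:momentum} with
\[
\ff=\max\{-T,\min\{x,T\}\}\,\bigl(1-\chi(y/T)\bigr)\,\mathbf e_x+a(|x|/T)\min\{y,T\}\,\mathbf e_y.
\]
Its divergence is nonnegative, and is at least $1$ for $|x|<T$. Moreover, $|\nabla\ff|\le C$ and $|\ff|\le C\min\{y,T\}$, so that $|\ff\cdot U|\le C\sqrt T\,e$. By \eqref{eq:sets}, the support of $\ff$ meets $\Omega_t$ in a set of volume at most $C(T+\cE_T)$. Since $p\ge0$, we obtain
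\[
\Pi(t)\le C\sqrt T\,\bigl(T+\cE_T(t)\bigr)+C\int_0^t(T+\cE_T).
\]
We insert this in \eqref{eq:gronwall} and absorb the term $CT^{-1/2}\cE_T(t)$. Gronwall's inequality gives $\cE_T\le CT$, and the second estimate follows from \eqref{eq:sets} and the bound for $\Pi$.
\end{proof}

We may replace $T$ by a fixed multiple $NT$ in this lemma and the next, and we do so without comment. In particular, \eqref{eq:sets} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:high}
\iint_{t\le NT,\ y\ge R/2}1\le\frac{CT^2}R,\qquad\iint_{t\le NT,\ y\ge R/2}|U|\le\frac{CT^2}{\sqrt R}.
\end{equation}

The next estimate goes beyond the integrability provided by the energy. It rests on the term $e\cL=\frac14|U|^4-g^2y^2$ in \eqref{eq:energy}.

\begin{lemma}[Quartic estimate]\label{lem:quartic}
We have
\[
\iint_{t,|x|,y,|\phi|\le T}|U|^4\le CT^3.
\]
\end{lemma}
\begin{proof}
Let $\Lambda=\max|u_\pm|+2$ and
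\[
q=\phi-\Lambda\sqrt{T^2+x^2}+(2\Lambda+3)T.
\]
By \eqref{eq:phi0}, $q\le CT-|x|$ at $t=0$. By \eqref{eq:paths}, along each particle path,
\[
\dot q\le\tfrac12|U|^2+\Lambda|U|-p\le|U-\bar u\mathbf e_x|^2+C-p,
\]
where $\bar u$ is the reference velocity of $\cE_T$. Let $J=\int_0^T|U-\bar u\mathbf e_x|^2dt$ along the path. Then $\int_{\Omega_0}J\le CT^2$ by Lemma~\ref{lem:apriori}. A particle on which $q$ is positive at some time $t\le T$ must start in $|x|\le CT+J$. These particles therefore fill a bounded set, of volume at most $CT$. On each of them, the integral of $p$ over the times when $q>0$ is at most $CT+J$. Together with \eqref{eq:sets}, this gives
\begin{equation}\label{eq:qplus}
\sup_{t\le T}\int_{\Omega_t\cap\{q>0\}}e\le CT,\qquad\iint_{t\le T,\ q>0}(e+p)\le CT^2.
\end{equation}

Choose a smooth function $\Theta$ with $0\le\Theta'\le1$ such that $\Theta=0$ on $(-\infty,0]$, $\Theta'=1$ on $[1,\Lambda+4]$, and $\Theta'=0$ on $[\Lambda+5,\infty)$. We apply \eqref{eq:energy} with $f=\Theta\bigl(q/(T+y)\bigr)$, regarding $q$ as a function of $\bx$ and $s=\phi$. We have
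\[
0\le f\le C,\qquad0\le f_s\le\frac1{T+y},\qquad|\nabla f|\le Cf_s.
\]
Hence
\[
\frac d{dt}\int_{\Omega_t}fe\ge\int_{\Omega_t}f_s(e+p)\bigl(\tfrac14|U|^2-C-gy\bigr).
\]
Since $f_s(C+gy)\le C$ and $f=0$ for $q\le0$, it follows from \eqref{eq:qplus} that
\[
\iint_{t\le T}f_s(e+p)|U|^2\le CT^2.
\]
In the region $|x|,y,|\phi|\le T$ we have $1\le q/(T+y)\le\Lambda+4$, so $f_s\ge1/(2T)$ there. This proves the lemma.
\end{proof}

\subsection{The weight carried by the bed}
For a function $f(t,x,s)$, we write $f_T=f(t/T,x/T,\phi/T)$. The following lemma says that the fluid with a given value of $\phi/T$ is supported by the part of the bed where $\phi/T$ takes the same value.

\begin{lemma}[Support by the bed]\label{lem:support}
Let $f$ belong to $C_c^\infty([0,\infty)\times\R^2)$, or let $f\in C_c^\infty([0,\infty)\times\R)$ be independent of $s$. Then
\[
g\iint f_T-\iint_\cB p\,f_T=o(T^2)\qquad\text{as }T\to\infty.
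\]
\end{lemma}
\begin{proof}
We integrate \eqref{eq:momentum} in time with $\ff=f_T\,\chi(y/R)\,\mathbf e_y$. The initial term is $O(T)$. The terms $D\ff\cdot U$ and $p\dv\ff$ are bounded by $C(1+e+p)/R$, so they contribute $O(T^2/R)$. The term $(\ff_s\cdot U)\cL$ is absent if $f$ is independent of $s$. Otherwise it is bounded by $CT^{-1}(|U|^3+R|U|)$ and supported where $t,|x|,y,|\phi|\le NT$ for some $N$. On this set, Lemmas~\ref{lem:apriori} and~\ref{lem:quartic} give
\[
\iint|U|^3\le\Bigl(\iint|U|^2\Bigr)^{1/2}\Bigl(\iint|U|^4\Bigr)^{1/2}\le CT^{5/2}.
\]
The contribution of this term is thus $O(T^{3/2}+RT)$. Finally, removing $\chi(y/R)$ from the gravity term costs $O(T^2/R)$ by \eqref{eq:high}.
\end{proof}

\subsection{Compensated integrability of the pressure}
We use the following inequality of Serre; see \cite[Theorem~2.3]{Serre1} and, for this product form, \cite[Theorem~2.1]{Serre2}.

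\begin{theorem}[Serre]\label{thm:serre}
Let $\mathbb A$ be a bounded, compactly supported field of symmetric positive semidefinite $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\[
\int_{\R^4}(\det\mathbb A)^{1/3}\le C_0\prod_{i=1}^4\|(\Div\mathbb A)_i\|^{1/3},
\]
where $\|\cdot\|$ denotes the total variation.
\end{theorem}

\begin{lemma}[Pressure estimates]\label{lem:pressure}
For every $N$, we have
\begin{equation}\label{eq:phigh}
\iint_{t,|x|\le NT,\ y\ge R}p=o(T^2).
\end{equation}
Moreover,
\begin{equation}\label{eq:psmall}
T^{-2}\iint_{t\le T,\ |x|\le2T}p\le C_0\,g^{1/3}M_T^{4/3}+o(1),
\end{equation}
where
\[
M_T=T^{-2}\iint_{t\le2T,\ |x|\le3T}(1+e+p)+T^{-1}\int_{\Omega_0\cap\{|x|\le3T\}}(1+|U|).
\]
\end{lemma}
\begin{proof}
We lift the flow periodically to $z\in\R$ and define
\[
\mathbb M=\begin{pmatrix}1&U^{\mathsf T}\\U&U\otimes U+p\,\mathrm{Id}\end{pmatrix}
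\]
in the fluid, and $\mathbb M=0$ elsewhere, including $t<0$. Then $\mathbb M\ge0$ and $\det\mathbb M=p^3$. The free surface moves with the fluid and carries no pressure, so it does not contribute to $\Div\mathbb M$. For a Lipschitz cutoff $\zeta\ge0$, we therefore have
\begin{equation}\label{eq:div}
\Div(\zeta\mathbb M)=\mathbb M\nabla_{t,\bx}\zeta+\zeta\,(1,U)\,\mathbf 1_{\Omega_0}\delta_{t=0}+\zeta\,(p\,\delta_\cB-g\mathbf 1_{\Omega_t})\,(0,\mathbf e_y).
\end{equation}
Both cutoffs below contain the factor $a(|z|/T)$. For $T\ge\ell$, integration in $z\in\R$ against a fixed power of this factor is comparable, with absolute constants, to $T$ times integration over $\T$.

First take $\zeta=\omega(t/T,x/T)\,a(|z|/T)\,(1-\chi(y/R))$, where $\omega\ge0$ is a smooth cutoff equal to $1$ on $[0,N]\times[-N,N]$. The initial and bed terms in \eqref{eq:div} vanish, and $|\nabla_{t,\bx}\zeta|\le C/R$. By \eqref{eq:high}, the time component has total variation at most $CT^3R^{-3/2}$. By Lemma~\ref{lem:apriori} and \eqref{eq:high}, each of the other three has total variation at most $CT^3/R$. Theorem~\ref{thm:serre} bounds $T$ times the left side of \eqref{eq:phigh} by $CT^4R^{-3/2}$. Since $R^{3/2}=T^{9/8}$, this proves \eqref{eq:phigh}.

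Next take $\zeta=\omega(t/T,x/T)\,a(|z|/T)$, where $0\le\omega\le1$ is a fixed smooth cutoff equal to $1$ on $[0,1]\times[-2,2]$ and supported in $[0,2)\times(-3,3)$. The $t$, $x$, and $z$ components of \eqref{eq:div} have total variation at most $C_0T^2M_T$. By Lemma~\ref{lem:support} applied to $\omega$, the $y$ component has total variation at most $C_0T^3(gM_T+o(1))$. Since $M_T$ is bounded, Theorem~\ref{thm:serre} gives \eqref{eq:psmall}.
\end{proof}

\section{The averaged flow}\label{sec:average}

\subsection{Averaged balance laws}
We evaluate cross-sectional integrals at $(Tt,Tx)$ and let $T\to\infty$. By Lemma~\ref{lem:apriori}, $\av1$ is locally bounded in $L^\infty_tL^2_x$, $\av u$ in $L^\infty_tL^{4/3}_x$, and $\av e$ in $L^\infty_tL^1_x$, while $\av p$ is locally bounded in $L^1_{t,x}$. Along a subsequence, we have weak limits
\[
\av1\rightharpoonup h\ \text{ in }L^2_{\rm loc},\qquad\av u\rightharpoonup m\ \text{ in }L^{4/3}_{\rm loc},
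\]
and weak limits of nonnegative measures on $[0,\infty)\times\R$,
\begin{gather*}
\av e\rightharpoonup E,\qquad\av{u^2}\rightharpoonup A,\qquad\av p\rightharpoonup P,\\
\av{v^2\mathbf 1_{y<R}}\rightharpoonup W,\qquad\av{g\min\{y,R\}}\rightharpoonup V.
\end{gather*}
From now on $(t,x)$ are the rescaled variables, except where they refer to the original flow. Integrals of limiting quantities are taken over $[0,\infty)\times\R$.

For a reference pair, put $A_{\bar u}=A-2\bar um+\bar u^2h$ and
\begin{equation}\label{eq:limitrelative}
\fe=E-\bar um+(\tfrac12\bar u^2-g\bar h)h+\tfrac12g\bar h^2,\qquad\fs=A_{\bar u}+P-gh\bar h+\tfrac12g\bar h^2.
\end{equation}
These are the limits of the quantities in \eqref{eq:relative} for the pair $(\bar h,\bar u)(t/T,x/T)$. We again write $\cE(t)=\int\fe$. On the lines where $\bar u_x$ jumps, we assign to it the mean of its one-sided values. We set $m^2/h=0$ where $h=0$.

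\begin{prop}[Averaged balance laws]\label{prop:averaged}
The limit satisfies $h_t+m_x=0$ with $h(0)=h_0$, and
\begin{equation}\label{eq:basic}
A\ge\frac{m^2}h,\qquad V\ge\tfrac12gh^2,\qquad E\ge\tfrac12A+\tfrac12W+V,\qquad P+W=V.
\end{equation}
For every reference pair and almost every $t$,
\begin{equation}\label{eq:relineq}
\cE(t)\le\cE_0-\int_0^t\!\!\int\bigl(\bar u_x\,\fs+(m-h\bar u)\,r_1+g(h-\bar h)\,r_2\bigr),
\end{equation}
where $\cE_0=\frac12\int\bigl(h_0(u_0-\bar u)^2+g(h_0-\bar h)^2\bigr)\big|_{t=0}\,dx$. Finally, with $\mathcal D=[0,1]\times(-2,2)$,
\begin{equation}\label{eq:Psmall}
P(\mathcal D)\le C_0\,g^{1/3}\Bigl(\int_0^2\!\!\int_{[-3,3]}(h+E)+\int_{-3}^3h_0(1+|u_0|)\,dx\Bigr)^{4/3}.
\end{equation}
\end{prop}
\begin{proof}
The continuity equation and the inequality for $E$ are immediate. For continuous bounded functions $\lambda(t,x)$ and $k(t,x)\ge0$, and for large $T$, we have
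\[
\av{u^2}\ge2\lambda\av u-\lambda^2\av1,\qquad\av{\min\{y,R\}}\ge\av{k-(k-y)_+}\ge k\av1-\tfrac12k^2.
\]
Passing to the limit and optimizing in $\lambda$ and $k$ gives the first two inequalities in \eqref{eq:basic}.

Next we use \eqref{eq:momentum} with $\ff=\omega(t/T,x/T)\min\{y,R\}\mathbf e_y$, where $\omega$ is a test function. The initial term and the terms containing derivatives of $\omega$ are $O(RT)$. The remaining integrand is $\omega\bigl((v^2+p)\mathbf 1_{y<R}-g\min\{y,R\}\bigr)$. In view of \eqref{eq:phigh}, this proves $P+W=V$. In particular $P\le V\le E$, so all five measures have locally finite time slices for almost every $t$, and \eqref{eq:Psmall} follows from \eqref{eq:psmall}.

To prove \eqref{eq:relineq}, suppose first that $\bar u_x$ is continuous. We divide \eqref{eq:relid} by $T$ and integrate against a nonnegative test function of time. The initial energy converges to $\cE_0$ by (ii) and (iii) of Definition~\ref{def:front}. The source terms converge weakly, and the left side is lower semicontinuous because $\fe\ge0$. For a general reference pair, we mollify $\bar u$ in $x$ with an even kernel. Then $\bar u_x$ converges boundedly at every point to the value assigned above, and $r_1,r_2$ converge boundedly almost everywhere.
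\end{proof}

We introduce the measure
\[
I=\tfrac12W+V-\tfrac12gh^2\ge0,
\]
which does not depend on the reference pair and represents energy stored in waves. By \eqref{eq:basic},
\begin{equation}\label{eq:coercive}
\fe\ge\tfrac12A_{\bar u}+I+\tfrac12g(h-\bar h)^2,\qquad A_{\bar u}\ge\frac{(m-h\bar u)^2}h,\qquad\fs\le2\fe.
\end{equation}

\subsection{The limiting potential and the action inequality}

\begin{lemma}[Convergence of the potential]\label{lem:potential}
Along a further subsequence, there is $\Phi\in L^\infty_{\rm loc}([0,\infty)\times\R)$ such that
\begin{gather}
\Phi(t,x)\le\inf_{x'}\Bigl\{\Phi_0(x')+\frac{(x-x')^2}{2t}\Bigr\}\quad\text{almost everywhere},\label{eq:upper}\\
\Phi_t+\tfrac12\Phi_x^2+gh\le0\quad\text{in the sense of distributions},\label{eq:HJ}
\end{gather}
and such that, for every bounded, uniformly continuous $f(t,x,s)$ with compact support in $(t,x)$,
\begin{equation}\label{eq:convergence}
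T^{-2}\iint f_T\to\iint h\,f(t,x,\Phi),\qquad T^{-2}\iint u\,f_T\to\iint m\,f(t,x,\Phi).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Phi^T(t,x,z)=T^{-1}\phi(Tt,Tx,z,0)$ be the rescaled potential on the bed. By \eqref{eq:hopflax},
\begin{equation}\label{eq:hopflaxT}
\Phi^T(t,x,z)\le\Phi^T(t',x',z')+\frac{(x-x')^2+(\ell/T)^2}{2(t-t')}\qquad(t'<t).
\end{equation}
Taking $t'=0$, $x'=x$, $z'=z$ in \eqref{eq:hopflax} and using \eqref{eq:phi0}, we see that $\Phi^T$ is locally bounded above.

To bound it below, fix $N>2$ and consider the particles starting in $|x|\le T$, whose volume is at least $T/C$. Let $\bar u$ be the reference velocity of $\cE_{NT}$. By Lemma~\ref{lem:apriori} and Chebyshev's inequality, at least half of these particles satisfy $\int_0^{NT}|U-\bar u\mathbf e_x|^2dt\le CT$, and so remain in $|x|\le C_1T$. Applying Lemma~\ref{lem:apriori} on this larger box, at least half of the latter also satisfy $\int_0^{NT}(e+p)\,dt\le CT$. By \eqref{eq:paths}, they have $|\phi|\le C_2T$ for $t\le NT$. Choose $f\ge0$ in Lemma~\ref{lem:support}, supported in $N-1<t<N$ and equal to $1$ on $[N-\frac23,N-\frac13]\times[-C_1,C_1]\times[-C_2,C_2]$. Then $\iint f_T\ge T^2/C$, so $f_T$ does not vanish identically on the bed. Thus $\Phi^T\ge-C$ at some point with $N-1<t<N$ and $|x|\le C$. By \eqref{eq:hopflaxT}, $\Phi^T$ is bounded below on $[0,N-2]\times[-N,N]$, uniformly in $T$.

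Let $\bar\Phi^T$ be the average of $\Phi^T$ in $z$, and let $\bar p^T$ be the average of the pressure on the bed, evaluated at $(Tt,Tx)$. Bernoulli's law and Jensen's inequality give
\[
\bar\Phi^T_t+\tfrac12(\bar\Phi^T_x)^2+\bar p^T\le0.
\]
Hence $\bar\Phi^T$ is nonincreasing in $t$, and $\bar\Phi^T_x$ is locally bounded in $L^2$. By compactness in $BV$, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a function $\Phi$. Lemma~\ref{lem:support} shows that $\bar p^T\rightharpoonup gh$, which proves \eqref{eq:HJ}. Inequality \eqref{eq:upper} follows from \eqref{eq:hopflaxT} with $t'=0$.

It remains to prove \eqref{eq:convergence}. Fix a smooth probability density $\rho$ supported in $(1,2)\times(-1,1)$. Let $\rho_\tau=\tau^{-2}\rho(\cdot/\tau)$ and, for $t>2\tau$, define
\[
\Phi_\tau^\pm(t,x)=\pm\tau+\iint\Phi(t\mp t',x-x')\,\rho_\tau(t',x')\,dt'dx'.
\]
These functions are smooth, and converge to $\Phi$ almost everywhere and locally boundedly as $\tau\to0$. Averaging \eqref{eq:hopflaxT} against $\rho_\tau$ shows that
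\[
\Phi^-_\tau\le\Phi^T\le\Phi_\tau^+
\]
on any compact subset of $\{t>2\tau\}$ once $T$ is large. Let $\omega\ge0$ be a test function supported in $\{t>2\tau\}$. Let $\kappa(t,x,s)$ be smooth, with values in $[0,1]$, equal to $1$ for $\Phi^-_\tau\le s\le\Phi^+_\tau$ and to $0$ for $s\notin[\Phi^-_\tau-\tau,\Phi^+_\tau+\tau]$. On the bed, $(\omega\kappa)_T=\omega_T$. Applying Lemma~\ref{lem:support} to $\omega$ and to $\omega\kappa$ and subtracting, we find
\[
\iint\bigl(\omega(1-\kappa)\bigr)_T=o(T^2).
\]
Thus, outside a part of the fluid of space-time volume $o(T^2)$, we have locally
\[
|\phi/T-\Phi_\tau^+|\le\Phi_\tau^+-\Phi_\tau^-+\tau.
\]

We may therefore replace $\phi/T$ by the continuous function $\Phi^+_\tau$ in the first integral of \eqref{eq:convergence}. If $\mu$ is a bounded modulus of continuity of $f$, the limiting error is at most the integral of $h\,\mu(\Phi_\tau^+-\Phi_\tau^-+\tau)$ over a compact set, which tends to zero with $\tau$. The same holds for the second integral, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:apriori}. Times $t\le t_0$ contribute $O(t_0)$ to both integrals. Letting $T\to\infty$, $\tau\to0$, and $t_0\to0$ in this order proves \eqref{eq:convergence}.
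\end{proof}

\begin{prop}[Action inequality]\label{prop:action}
Let $F\in C^1(\R)$ satisfy $0\le F'\le1$. Let $\alpha(t)\ge0$, $G(t,x)$, and $\omega(t,x)\ge0$ be Lipschitz, with $\omega$ compactly supported in $[0,\infty)\times\R$. Put
\[
r=\alpha\Phi+G,\qquad\mathcal Q=h(\alpha'\Phi+G_t)+mG_x+\alpha\frac{m^2}{2h}.
\]
Then
\begin{multline}\label{eq:action}
\int h_0\,\omega F(\alpha\Phi_0+G)\big|_{t=0}\,dx+\iint F(r)\,(h\omega_t+m\omega_x)\\
+\iint\omega F'(r)\,\mathcal Q\ \le\ \iint\alpha\omega\,(V+P).
\end{multline}
\end{prop}
\begin{proof}
By mollification, we may assume that $\alpha$, $G$, and $\omega$ are smooth. Choose a smooth function $\kappa(s)$ with $0\le\kappa'\le1$ and $\kappa'$ compactly supported, such that $\kappa(s)=s$ on an interval containing the values of $\Phi$ and $\Phi_0$ over the support of $\omega$. Let $f=\omega F(\alpha\kappa(s)+G)$. Then $f$ and its first derivatives are bounded and uniformly continuous, and $0\le f_s\le\alpha\omega$.

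We apply \eqref{eq:mass} to $Tf_T\,\chi(y/R)$, integrate in time, and divide by $T^2$. This gives
\begin{multline*}
T^{-1}\int_{\Omega_0}f_T\chi+T^{-2}\iint\chi\,\bigl((f_t)_T+u(f_x)_T+\tfrac12|U|^2(f_s)_T\bigr)\\
=T^{-2}\iint\chi\,(f_s)_T\,(gy+p)-\frac1{TR}\iint f_T\,\chi'\,v.
\end{multline*}
By \eqref{eq:high}, the last term is $O(TR^{-3/2})=o(1)$. Since $y\chi(y/R)\le\min\{y,R\}$, the upper limit of the right side is at most $\iint\alpha\omega(V+P)$. On the left we use $\frac12|U|^2\ge\lambda u-\frac12\lambda^2$, where $\lambda$ is a continuous function of the rescaled variables. The factor $\chi$ can then be removed by \eqref{eq:high}, and we pass to the limit by \eqref{eq:phi0} and \eqref{eq:convergence}. Optimizing in $\lambda$ gives \eqref{eq:action}.
\end{proof}

A first consequence is that the waves cannot lower the pressure by much. The proof uses a duality argument familiar from first-order mean field games~\cite{Cardaliaguet}.

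\begin{cor}[Lower bound for the stress]\label{cor:stress}
For every reference pair, $\fs\ge-\frac12I$.
\end{cor}
\begin{proof}
Let $\omega\ge0$ be a test function supported in $\{t>0\}$. By \eqref{eq:HJ} and convexity,
\[
\partial_t\Phi^+_\tau+\tfrac12(\partial_x\Phi_\tau^+)^2\le-g\,h*\rho_\tau.
\]
Testing the continuity equation with $\omega\Phi_\tau^+$, we obtain
\begin{align*}
\iint\Phi_\tau^+(h\omega_t+m\omega_x)&=-\iint\omega\,(h\,\partial_t\Phi_\tau^++m\,\partial_x\Phi_\tau^+)\\
&\ge\iint\omega\Bigl(gh\,(h*\rho_\tau)-\frac{m^2}{2h}\Bigr).
\end{align*}
We let $\tau\to0$, using $h\in L^2_{\rm loc}$, and compare with \eqref{eq:action} for $F(r)=r$, $\alpha=1$, $G=0$. This gives $V+P\ge gh^2$. Put $V'=V-\frac12gh^2$. Since $P=V-W$, the last inequality reads $W\le2V'$. Therefore
\[
\fs=A_{\bar u}+\tfrac12g(h-\bar h)^2+V'-W\ge V'-W\ge-\tfrac12\bigl(\tfrac12W+V'\bigr)=-\tfrac12I.\qedhere
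\]
\end{proof}

\section{Fronts with very different end depths}\label{sec:dam}

In this section we suppose that $c>0$ and that $d$ is small compared with both $H$ and $c^2/g$. We show that the deep stream must spread almost as it would over a dry bed. Its leading particles then acquire a potential that the wet bed below them cannot have.

Using the symmetries of the problem, we normalize
\begin{equation}\label{eq:normdam}
g=1,\qquad(h_+,u_+)=(d,0),\qquad(h_-,u_-)=(H,1-2\sqrt H),
\end{equation}
so that $c=1$. Constants $C$ are absolute in this section, and $C_H$ may depend on $H$. Ritter's solution of the shallow-water equations over a dry bed~\cite{Stoker} is
\[
\hat h=\frac{(1-\xi)^2}9,\qquad\hat u=\frac{1+2\xi}3,\qquad\xi=\max\bigl\{1-3\sqrt H,\ \min\{x/t,1\}\bigr\}.
\]
It satisfies $r_1=r_2=0$ and $0\le\hat u_x\le2/(3t)$.

\begin{lemma}[Comparison with the dry bed]\label{lem:ritter}
Assume \eqref{eq:normdam} and $d\le1$. The averaged flow of a global front satisfies, for almost every $t\in(0,1)$,
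\begin{equation}\label{eq:ritter}
\int_{x\le3}\bigl(\tfrac12A_{\hat u}+V-h\hat h+\tfrac12\hat h^2\bigr)\le120\,d.
\end{equation}
\end{lemma}
\begin{proof}
Fix $t_1,\tau\in(0,1]$ and put $L=5(t_1+\tau)$. On $[0,t_1]$ we use the reference pair
\[
(\bar h,\bar u)=\begin{cases}
(\hat h,\hat u)(t+\tau,x),&x\le L,\\[2pt]
\bigl(0,\ \min\{1,(2L-x)/(L-t)\}\bigr),&L\le x\le2L,\\[2pt]
\bigl(d\min\{1,(x-2L)/L\},\ 0\bigr),&x\ge2L.
\end{cases}
\]
Its initial relative energy satisfies $\cE_0\le C_H\tau+3dL$. We estimate the source terms in \eqref{eq:relineq} in the three regions.

For $x\le L$, we have $r_1=r_2=0$, and Corollary~\ref{cor:stress} gives $-\bar u_x\fs\le I/(3(t+\tau))$. For $L\le x\le2L$, again $r_1=r_2=0$, and \eqref{eq:coercive} gives $-\bar u_x\fs\le2\fe/(L-t)\le5\fe/(2L)$. For $x>2L$, the only source is $-mr_1$, where $r_1=d/L$ on $(2L,3L)$ and $r_1=0$ beyond. There
\[
\frac dL|m|\le\frac1L\Bigl(\frac{m^2}{2h}+\tfrac12d^2h\Bigr)\le\frac1L\Bigl(\frac{m^2}{2h}+\tfrac12(h-\bar h)^2+d\Bigr)\le\frac{\fe+d}L.
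\]
Let $Q(t)=\esssup_{t'\le t}\int_\R I(t')$, which is finite and independent of the reference pair. We have shown that, for almost every $t\le t_1$,
\[
\cE(t)\le C_H\tau+4dL+\frac13\int_0^{t_1}\frac{Q(t')}{t'+\tau}\,dt'+\frac5{2L}\int_0^t\cE.
\]
Since $5t_1/(2L)\le\frac12$ and $\exp(\frac12)<2$, Gronwall's inequality gives
\begin{equation}\label{eq:ritterE}
\esssup_{t\le t_1}\cE(t)\le2C_H\tau+40d(t_1+\tau)+\frac23\int_0^{t_1}\frac{Q(t')}{t'+\tau}\,dt'.
\end{equation}
By \eqref{eq:coercive}, the left side is at least $Q(t_1)$. This holds for every $t_1\le1$, so a second application of Gronwall's inequality yields
\[
Q(t)\le120\,d\,(t+\tau)+2C_H\,\tau^{1/3}(t+\tau)^{2/3}.
\]
Letting $\tau\to0$, we obtain $Q(t)\le120\,d\,t$. We insert this in \eqref{eq:ritterE} with $t_1=1$ and let $\tau\to0$ again. By \eqref{eq:coercive}, this proves \eqref{eq:ritter}.
\end{proof}

\begin{prop}[Breakdown over shallow water]\label{prop:dam}
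There is an absolute constant $K_1\ge1$ such that no global classical front exists if $c>0$ and $\min\{H,c^2/g\}\ge K_1d$.
\end{prop}
\begin{proof}
Suppose that a global front exists, and normalize as in \eqref{eq:normdam}. Let $\varepsilon\in(0,1)$ be a small absolute constant, to be fixed below, and put $\delta=\varepsilon\min\{H,1\}$. Then $d\le\delta/(\varepsilon K_1)$. We isolate the leading part of the deep stream by means of
\[
Z(t,x)=\int_x^\infty\hat h(t,x')\,dx',\qquad\omega=a(Z/\delta)^2\,a(x-t)^2.
\]
For $t\le1$, the function $\omega$ is Lipschitz, with compact support contained in $\{Z\le2\delta,\ x\le3\}$. We have $Z_t+\hat uZ_x=0$, and $\hat u=1$ for $x\ge t$. Hence $\omega_t+\hat u\omega_x=0$.

In the fan $1-3\sqrt H\le x/t\le1$, we have $Z=t\hat h^{3/2}=(t-x)^3/(27t^2)$. To the left of the fan, $Z$ increases at the rate $H$ as $x$ decreases. It follows that, on the support of $\omega$,
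\begin{equation}\label{eq:tip}
\hat h\le k(t):=\min\{H,(2\delta/t)^{2/3}\},\qquad t-x\le(54\varepsilon)^{1/3}+2\varepsilon.
\end{equation}
Moreover,
\[
\int_0^1k\,dt\le\min\{H,5\delta^{2/3}\}\le\min\{5\varepsilon^{2/3},\ 5\delta/\varepsilon\}.
\]

Let $M(t)=\int\omega h\,dx$. Since $|\omega_x|\le2\sqrt\omega\,(1+k/\delta)$, Lemma~\ref{lem:ritter} gives
\[
|M'|\le\int|h\omega_t+m\omega_x|\,dx=\int|\omega_x|\,|m-h\hat u|\,dx\le C\,(1+k/\delta)\sqrt{Md}.
\]
We have $M(0)\le2\delta+2d$. If $K_1$ is large in terms of $\varepsilon$, it follows that $M\le9\delta$ on $[0,1]$, and hence
\begin{equation}\label{eq:flux}
\int_0^1\!\!\int|h\omega_t+m\omega_x|\le C\varepsilon^{-1}\sqrt{d\delta}.
\end{equation}
Also, $P\le V$ and \eqref{eq:ritter} give
\begin{equation}\label{eq:head}
\int_0^1\!\!\int\omega\,(V+P)\le240\,d+2\int_0^1kM\,dt\le240\,d+90\,\varepsilon^{2/3}\delta.
\end{equation}

We now apply Proposition~\ref{prop:action} with $\alpha=1$ and $G=-x+t/2$, so that $\mathcal Q=(m-h)^2/(2h)\ge0$. We choose $F$ equal to $0$ on $(-\infty,-\frac14]$ and to $\frac18$ on $[0,\infty)$. We multiply $\omega$ by a cutoff in time, with values in $[0,1]$, equal to $1$ on $[0,\frac34]$ and to $0$ for $t\ge1$.

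At $t=0$ and $x<0$, we have $\Phi_0+G=2\sqrt H\,|x|\ge0$. The initial term in \eqref{eq:action} is therefore at least $\delta/8$. Choose $\varepsilon$ so small that \eqref{eq:tip} gives $t-x\le\frac18$. For $t\ge\frac34$, the support of $\omega$ then lies in $x>0$, where $\Phi\le\Phi_0=0$ by \eqref{eq:upper}. Thus
\[
r\le-x+\tfrac t2\le-\tfrac t2+\tfrac18\le-\tfrac14
\]
there, and the derivative of the time cutoff does not contribute. Combining \eqref{eq:action}, \eqref{eq:flux}, and \eqref{eq:head}, we arrive at
\[
\frac\delta8\le C\varepsilon^{-1}\sqrt{d\delta}+240\,d+90\,\varepsilon^{2/3}\delta.
\]
This is impossible if we first fix $\varepsilon$ small and then take $K_1$ large.
\end{proof}

\section{Colliding streams and finite lifespan}\label{sec:collision}

It remains to consider comparable depths and a large difference of velocities. Here we normalize
\begin{equation}\label{eq:normcollision}
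u_\pm=\mp1,\qquad1=d\le H\le K_1,\qquad0<g\le1,
\end{equation}
so that a high Froude number corresponds to small $g$. Constants $C$ depend only on $K_1$ and are therefore absolute. Let $\bar h(x)$ interpolate linearly between $h_-$ and $h_+$ on $[-1,1]$. For $t<t_1$, let
\begin{equation}\label{eq:focus}
\bar u=\max\Bigl\{-1,\ \min\Bigl\{1,\ \frac{-x}{t_1-t}\Bigr\}\Bigr\}.
\end{equation}
This function solves Burgers' equation, so $r_1=g\bar h_x$ and $r_2=(\bar h\bar u)_x$.

\begin{lemma}[Smallness of the pressure]\label{lem:bounds}
Under \eqref{eq:normcollision}, the averaged flow of a global front satisfies
\[
\int_0^2\!\!\int_{[-3,3]}(h+|m|+E)\le C,\qquad P(\mathcal D)\le Cg^{1/3}.
\]
\end{lemma}
\begin{proof}
Take $t_1=3$ and $t\le2$. By \eqref{eq:coercive},
\[
|m-h\bar u|\le\tfrac12h+\fe,\qquad gh+g|h-\bar h|\le C(1+\fe).
\]
The source term in \eqref{eq:relineq} is thus at most $C(1+\fe)$, and it vanishes for $|x|>3$. Hence $\cE\le C$. Since $|m|\le\frac32h+\fe$, testing the continuity equation with $\exp(-|x|)$ gives $\int\exp(-|x|)\,h\,dx\le C$ for $t\le2$. By \eqref{eq:limitrelative}, $E\le2\fe+Ch$. This proves the first estimate, and the second follows from \eqref{eq:Psmall}.
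\end{proof}

\begin{prop}[Breakdown of colliding streams]\label{prop:collision}
There is an absolute constant $g_0\in(0,1]$ such that no global classical front satisfies \eqref{eq:normcollision} with $g\le g_0$.
\end{prop}
\begin{proof}
Suppose that a global front exists. We estimate
\[
\mathcal J=\iint_{\mathcal D}(1-t)(V+P)
\]
from above by the energy inequality, and from below by the action inequality.

For the upper bound, we use \eqref{eq:focus} with $t_1=1$. Then $\cE_0\le\frac16(h_-+h_+)+Cg$. The source terms in \eqref{eq:relineq} vanish for $|x|>1$, and
\[
-\bar u_x\fs\le\frac{A_{\bar u}+P+Cg}{1-t},\qquad|r_1|\le Cg,\qquad|r_2|\le\frac C{1-t}.
\]
We multiply \eqref{eq:relineq} by $2(1-t)$ and integrate over $(0,1)$, which gives the source terms the weight $(1-t)^2$. By Lemma~\ref{lem:bounds},
\[
\int_0^12(1-t)\,\cE(t)\,dt\le\frac{h_-+h_+}6+\iint_{\mathcal D}(1-t)A_{\bar u}+Cg^{1/3}.
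\]
On the other hand, \eqref{eq:basic} gives
\[
2\fe\ge A_{\bar u}+W+2V-Cgh=A_{\bar u}+3(V+P)-4P-Cgh.
\]
The terms containing $A_{\bar u}$ are finite and cancel. Using Lemma~\ref{lem:bounds} once more, we obtain
\begin{equation}\label{eq:Jupper}
\mathcal J\le\frac{h_-+h_+}{18}+Cg^{1/3}.
\end{equation}

For the lower bound, note that $\Phi_0=-|x|$, so \eqref{eq:upper} gives
\[
\Phi\le\Psi:=-|x|-t/2.
\]
Define a function $b(\sigma)$ on $[0,1]$ parametrically by
\[
\sigma=\lambda(1-\log\lambda),\qquad b=\lambda^2\bigl(\tfrac12-\log\lambda\bigr),\qquad0\le\lambda\le1.
\]
Then $b(0)=0$ and $b'(\sigma)=2\lambda$. Direct calculation gives
\begin{equation}\label{eq:b}
\sigma b'-2b=\tfrac14(b')^2,\qquad\int_0^1b\,d\sigma=\frac1{18}+\frac2{27}=\frac7{54}.
\end{equation}
In the triangle $\triangle=\{0\le t<1,\ |x|<1-t\}$, set
\[
\theta(t,x)=(1-t)^2\,b\Bigl(1-\frac{|x|}{1-t}\Bigr),
\]
and set $\theta=0$ elsewhere. This function is Lipschitz, and by \eqref{eq:b},
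\begin{equation}\label{eq:theta}
\theta_t-\sgn(x)\,\theta_x=\frac{\theta_x^2}{4(1-t)}\qquad\text{almost everywhere in }\triangle.
\end{equation}

We apply Proposition~\ref{prop:action} with $\alpha=(1-t)_+$, $G=-\alpha\Psi+\theta/2$, and with $F$ vanishing on $(-\infty,0]$. We take $0\le\omega\le1$ equal to $1$ near $\overline\triangle$ and supported in $|x|<2$. Outside $\triangle$, we have $r=\alpha(\Phi-\Psi)\le0$, so $F(r)=F'(r)=0$. In particular, the second term in \eqref{eq:action} vanishes. Inside $\triangle$, writing $\xi=m/h+\sgn x$ where $h>0$, we find
\[
\mathcal Q=h\,(\Psi-\Phi)+\frac h2\bigl((1-t)\xi^2+\xi\theta_x+\theta_t-\sgn(x)\,\theta_x\bigr)\ge0
\]
by \eqref{eq:theta}. Hence $\int h_0F(\theta(0,x)/2)\,dx\le\mathcal J$. Letting $F(r)$ tend to $r_+$ and using \eqref{eq:b}, we obtain
\begin{equation}\label{eq:Jlower}
\mathcal J\ge\frac7{108}\,(h_-+h_+).
\end{equation}
Since $\frac7{108}-\frac1{18}=\frac1{108}$ and $h_-+h_+\ge2$, the bounds \eqref{eq:Jupper} and \eqref{eq:Jlower} are incompatible for small $g$.
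\end{proof}

The two propositions together give our main theorem.

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $K$ with the following property. Let $g>0$, $h_\pm>0$, and $u_\pm\in\R$ satisfy
\begin{equation}\label{eq:criterion}
u_--u_++2\sqrt{g\max\{h_-,h_+\}}\ \ge\ K\sqrt{g\min\{h_-,h_+\}}.
\end{equation}
Then every classical front with end states $(h_\pm,u_\pm)$, in two dimensions or in three dimensions with any transverse period, has a finite lifespan $T_*$.
\end{theorem}
\begin{proof}
Let $K=2\sqrt{K_1}+2/\sqrt{g_0}$. In the notation \eqref{eq:c}, the hypothesis is $c\ge K\sqrt{gd}$. If $H\ge K_1d$, then $\min\{H,c^2/g\}\ge K_1d$, and Proposition~\ref{prop:dam} applies. If $H<K_1d$, then
\[
u_--u_+=c-2\sqrt{gH}\ge2\sqrt{gd/g_0}.
\]
We pass to the frame moving with velocity $(u_-+u_+)/2$, and take $d$ and $(u_--u_+)/2$ as units of length and velocity. The end states then satisfy \eqref{eq:normcollision}, with gravity $4gd/(u_--u_+)^2\le g_0$. Proposition~\ref{prop:collision} applies.
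\end{proof}

\begin{remark}
Definition~\ref{def:front} admits overturned surfaces of any shape. The theorem therefore says that, in finite time, the surface meets itself or the bed, or the solution loses the regularity required there. The proof does not decide which of these occurs, and gives no estimate for $T_*$. Some threshold is necessary, since a uniform stream satisfies \eqref{eq:criterion} with $K=2$. The constant $K$ could be computed from the inequalities above, but it would be far larger than the experiments of~\cite{Favre} suggest. Nothing is asserted about weak bores.
\end{remark}

\section{Examples satisfying the breakdown criterion}\label{sec:examples}

We first translate \eqref{eq:criterion} into the terms of hydraulics.

\begin{example}[Bores and hydraulic jumps]
Suppose that the entropy solution of the shallow-water Riemann problem with data $(h_\pm,u_\pm)$ contains a bore of depth ratio at least $1+\sqrt2K$. Then \eqref{eq:criterion} holds. To see this, assume by reflection that $h_+=d$, and let $(h_*,u_*)$ be the intermediate state. Then $h_*\ge(1+\sqrt2K)d$, so the right wave is a bore, and the Rankine--Hugoniot conditions~\cite{Stoker} give
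\[
u_*-u_+=(h_*-d)\sqrt{\frac{g(h_*+d)}{2h_*d}}\ge\frac{h_*-d}{\sqrt2\,d}\sqrt{gd}\ge K\sqrt{gd}.
\]
The left wave gives $u_*\le u_-+2\sqrt{gH}$, whether it is a bore or a rarefaction. Hence $c\ge K\sqrt{gd}$. For a single bore of Froude number $\mathrm{Fr}$, the depth ratio $n$ satisfies $\mathrm{Fr}^2=n(n+1)/2\le n^2$. Thus every bore with $\mathrm{Fr}\ge1+\sqrt2K$ has a finite lifespan.
\end{example}

\begin{example}[Dam break over a wet bed]
Let the fluid start from rest below a smooth graph of positive height, equal to $h_\pm$ for large $\pm x$. Such data have a local smooth solution by~\cite{ABZ}. Here \eqref{eq:criterion} reduces to
\[
\max\{h_-,h_+\}\ge\tfrac14K^2\min\{h_-,h_+\}.
\]
Under this condition the solution cannot be continued as a global classical front, however gently the initial surface slopes from one level to the other.
\end{example}

\begin{example}[Removal of the surface pressure]
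Consider the irrotational case of the steady fronts in~\cite{CWZ}, with mass flux $m_0>0$ and pressure step $\beta<0$. In the frame of the pressure, their end states are
\[
(h_-,u_-)=(d_-,-m_0/d_-),\qquad(h_+,u_+)=(d_+(\beta),-m_0/d_+(\beta)),
\]
where $d_-$ is the prescribed depth and $d_+(\beta)<d_-$ is the conjugate depth. By \cite[Section~2]{CWZ}, $d_+(\beta)\to0$ as $\beta\to-\infty$. Since $u_->u_+$, condition \eqref{eq:criterion} holds as soon as $d_+(\beta)\le4d_-/K^2$. A front with these end states that is steady under the applied pressure exists for all time. By Theorem~\ref{thm:main}, once the pressure is removed, no classical front with the same end states does.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq, and C. Zuily, \emph{Cauchy theory for the gravity water waves system with non-localized initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 337--395.

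\bibitem{AIT} T. Alazard, M. Ifrim, and D. Tataru, \emph{A Morawetz inequality for water waves}, Amer. J. Math. \textbf{144} (2022), 607--699.

\bibitem{AZ} T. Alazard and C. Zuily, \emph{Virial theorems and equipartition of energy for water-waves}, arXiv:2304.07872.

\bibitem{BL} T. B. Benjamin and M. J. Lighthill, \emph{On cnoidal waves and bores}, Proc. Roy. Soc. London Ser. A \textbf{224} (1954), 448--460.

\bibitem{BO} T. B. Benjamin and P. J. Olver, \emph{Hamiltonian structure, symmetries and conservation laws for water waves}, J. Fluid Mech. \textbf{125} (1982), 137--185.

\bibitem{Cardaliaguet} P. Cardaliaguet, \emph{Weak solutions for first order mean field games with local coupling}, in: Analysis and Geometry in Control Theory and its Applications, Springer, 2015, 111--158.

\bibitem{Splash} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. \textbf{178} (2013), 1061--1134.

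\bibitem{Turning} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and M. L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. \textbf{175} (2012), 909--948.

\bibitem{CWW} R. M. Chen, S. Walsh, and M. H. Wheeler, \emph{Existence and qualitative theory for stratified solitary water waves}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 517--576.

\bibitem{CWZ} J. Chu, Z. Wang, and Y. Zhang, \emph{Global bifurcation of water-wave fronts generated by surface pressure}, arXiv:2609.28024.

\bibitem{Coutand} D. Coutand, \emph{Finite time singularity formation for moving interface Euler equations}, arXiv:1701.01699.

\bibitem{CS} D. Coutand and S. Shkoller, \emph{On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys. \textbf{325} (2014), 143--183.

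\bibitem{Dafermos} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. \textbf{70} (1979), 167--179.

\bibitem{DiPerna} R. J. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. \textbf{28} (1979), 137--188.

\bibitem{EGS} G. A. El, R. H. J. Grimshaw, and N. F. Smyth, \emph{Unsteady undular bores in fully nonlinear shallow-water theory}, Phys. Fluids \textbf{18} (2006), 027104.

\bibitem{Favre} H. Favre, \emph{\'Etude th\'eorique et exp\'erimentale des ondes de translation dans les canaux d\'ecouverts}, Dunod, Paris, 1935.

\bibitem{Lannes} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. \textbf{18} (2005), 605--654.

\bibitem{LY} T. Luo and S. Yang, \emph{Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow}, arXiv:2610.23605.

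\bibitem{Peregrine} D. H. Peregrine, \emph{Calculations of the development of an undular bore}, J. Fluid Mech. \textbf{25} (1966), 321--330.

\bibitem{Rayleigh} Lord Rayleigh, \emph{On the theory of long waves and bores}, Proc. Roy. Soc. London Ser. A \textbf{90} (1914), 324--328.

\bibitem{Serre1} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{Serre2} D. Serre, \emph{Mixed determinants, compensated integrability and new a priori estimates in gas dynamics}, arXiv:2302.06234.

\bibitem{Sideris} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. \textbf{101} (1985), 475--485.

\bibitem{Stoker} J. J. Stoker, \emph{Water Waves: The Mathematical Theory with Applications}, Interscience, New York, 1957.

\bibitem{TP} A. F. Teles da Silva and D. H. Peregrine, \emph{Nonsteady computations of undular and breaking bores}, Proceedings of the 22nd International Conference on Coastal Engineering, 1990, Chapter 77.

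\bibitem{Wu} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. \textbf{12} (1999), 445--495.

\bibitem{Zhou} Y. Zhou, \emph{Formulation of finite-time singularity for free-surface Euler equations}, arXiv:1211.4299.

\end{thebibliography}

\end{document}
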